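\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[mathscr]{euscript}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{AAA}{Theorem A}
\newtheorem*{BBB}{Theorem B}
\newtheorem*{CCC}{Theorem C}
\numberwithin{equation}{section}
\newcommand\R{\mathbb R}
\newcommand\e{\varepsilon}
\newcommand\na{\nabla}
\newcommand\G{\mathcal G}
\newcommand\M{\mathcal M}
\newcommand\LL{\mathcal L}
\newcommand\NN{\mathscr N}
\newcommand\dist{\operatorname{dist}}
\newcommand\Per{\operatorname{Per}}
\renewcommand\div{\operatorname{div}}

\title[Regularity of the free boundary for $p$ close to one]{Full regularity up to dimension seven for a two-phase $p$-Laplace variational problem with $p$ close to one}
\author{Claude}
\date{Autonomous unpublished manuscript}

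\begin{document}
\begin{abstract}
We consider local minimizers of
$$J(u)=\int_\Omega|\na u|^p+\lambda_+^p\chi_{\{u>0\}}+\lambda_-^p\chi_{\{u\le0\}},\qquad \Omega\subset\R^N,\quad\lambda_+>\lambda_->0,$$
for $p$ close to $1$. We prove that the free boundary has no singular points if $N\le7$ and only isolated ones if $N=8$. If $N\ge9$, the Hausdorff dimension of the singular set is at most $N-8+o(1)$ as $p\to1$. No sign condition or symmetry is assumed. The best bound previously known for these exponents was $N-2-\eta$, for nonnegative minimizers. For $p=2$ singularities do occur in $\R^7$.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let $\Omega\subset\R^N$ be open, $N\ge2$, $1<p<\infty$ and $\lambda_+>\lambda_->0$. We are concerned with the singular points of the free boundary $\Gamma=\partial\{u>0\}\cap\Omega$ of a local minimizer of
\begin{equation}\label{J}
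J(u)=\int_\Omega|\na u|^p+\lambda_+^p\chi_{\{u>0\}}+\lambda_-^p\chi_{\{u\le0\}}.
\end{equation}

For $p=2$ the monotonicity formulas of Alt, Caffarelli and Friedman \cite{ACF} and of Weiss \cite{W} reduce the question to homogeneous one-phase minimizers. These are flat for $N\le4$ \cite{CJK,JS} and, by the recent preprint \cite{OAI}, for $N\le6$. A singular one exists in $\R^7$ \cite{DJ}.

For $p\ne2$ blow-up limits are not known to be homogeneous, and much less has been proved. Dipierro and Karakhanyan \cite{DK} showed that at a free boundary point either $\Gamma$ is smooth or $u$ grows linearly. They deduced that $u$ is locally Lipschitz and that the singular set is $\mathcal H^{N-1}$-null, extending the one-phase theory of Danielli and Petrosyan \cite{DP}. For nonnegative minimizers, De Rosa, Neumayer and Yu \cite{DNY} recently proved that the singular set is empty if $N=2$ and is $\mathcal H^{N-2-\eta}$-null, for some $\eta(N,p)>0$, if $N\ge3$. Earlier planar results are in \cite{DP2,K}. For $N\ge3$, as far as we know, full regularity was available only for $p$ close to $2$, by Petrosyan's perturbation argument \cite{P}.

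Here we treat $p$ close to $1$, and find more regularity than for $p=2$: free boundaries are smooth in all dimensions $N\le7$. The reason is that the free boundaries of blow-up limits approach area minimizing hypersurfaces as $p\to1$. Regularity has been transferred from minimal surfaces in other singular limits, by Caffarelli and Valdinoci \cite{CV} for the fractional perimeter and by De Silva and Savin \cite{DS2} for Alt--Phillips functionals with negative exponents, and our overall plan is the same. A $\Gamma$-limit of Bernoulli functionals as $p\to1$ was studied in \cite{KS}. The specific difficulty of \eqref{J} is that the ellipticity ratio of $\Delta_p$ is $p-1$. Consequently the known non-degeneracy, density and flatness theorems give no information in the limit, and have to be replaced.

\section*{Basic Notations}
\begin{tabbing}
$c,C$ \hspace{3cm}\= positive constants, depending only on $N$ unless we say otherwise,\\
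$q$\> $p-1$,\\
$x=(x',x_N)$\> a point of $\R^{N-1}\times\R$; $\na'$, $\Delta'$ and the balls $B'_r$ refer to $x'$,\\
$\Omega^+=\Omega^+(u)$\> the set $\{u>0\}$, with free boundary $\Gamma=\Gamma(u)$,\\
$\NN(u)$\> the singular points of $\Gamma$,\\
$\Per(E;B)$\> the perimeter of $E$ in $B$.
\end{tabbing}

\section{Main Results}
\subsection{Setup}
After multiplying $u$ by a constant and subtracting a constant from $J$, we may assume
$$J(u)=\int|\na u|^p+q\chi_{\{u>0\}}.$$
A local minimizer is a function that minimizes $J$ under compactly supported perturbations. A point of $\Gamma$ is \emph{regular} if near it $\Omega^+$ is, in suitable coordinates, the supergraph of a $C^{1,\alpha}$ function. The other points form the relatively closed set $\NN(u)$.

For an open set $E$ and $x\in\partial E$, the \emph{flatness} $h_E(x,r)$ is the least $h\ge0$ for which there is a unit vector $e$ with
\begin{equation}\label{flat}
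\{z:(z-x)\cdot e>hr\}\subset E\subset\{z:(z-x)\cdot e\ge-hr\}\quad\text{in }B_r(x).
\end{equation}
We write $h_u$ for $h_{\Omega^+(u)}$. Our first result is a dichotomy of the type found in \cite{DK}, with a critical flatness constant that does not degenerate as $p\to1$.

\begin{AAA}
There are $h_0>0$ and $p_0>1$, depending only on $N$, with the following property. If $1<p\le p_0$, $u$ is a local minimizer of \eqref{J} and $x_0\in\Gamma$, then
\begin{itemize}
\item either $\liminf_{r\to0}h_u(x_0,r)\ge h_0$,
\item or $x_0$ is a regular point.
\end{itemize}
\end{AAA}

The main result says that the first alternative never occurs in dimensions up to seven.

\begin{BBB}
Let $u$ be a local minimizer of \eqref{J}.
\begin{itemize}
\item[(i)] If $N\le7$ and $1<p\le p_0(N)$, then $\NN(u)=\emptyset$.
\item[(ii)] If $N=8$ and $1<p\le p_0(8)$, then $\NN(u)$ is locally finite in $\Omega$.
\item[(iii)] If $N\ge9$, $s>N-8$ and $1<p\le p_0(N,s)$, then $\mathcal H^s(\NN(u))=0$.
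\end{itemize}
In each case $p_0>1$ depends only on the quantities indicated.
\end{BBB}

We also obtain a theorem of Bernstein type.

\begin{CCC}
Let $N\le7$ and $1<p\le p_0(N)$. If $u$ is a globally Lipschitz local minimizer in $\R^N$ and $\Gamma\neq\emptyset$, then after a rigid motion $u=ax_N^+-bx_N^-$, where $a>0$, $b\ge0$ and $a^p-b^p=1$.
\end{CCC}

By \cite{DJ}, Theorems B(i) and C are false for $N=7$ and $p=2$, so some restriction on $p$ is necessary. Our $p_0$ comes from compactness and is not explicit. We do not obtain the exact dimension bound $N-8$ for a fixed $p$ when $N\ge9$. Nor do we decide whether free boundaries in $\R^3$ are smooth for every $p$.

\subsection{Strategy of the proofs}
Blow-up limits at singular points are nonnegative and satisfy $|\na u|\le1$. For such minimizers we show that $\{0<u<cqr\}$ fills a fraction at most $Cq$ of any ball of radius $r$. This gives density estimates independent of $p$, and convergence of $\Omega^+$ to a perimeter minimizer.

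The core of the paper is a gap theorem, uniform in $p$: if $\Gamma$ is $\e$-flat at all points and scales, with $\e$ small, then it is a hyperplane. The equation is uniformly elliptic only after the normal variable is stretched by $q^{-1/2}$, so linearization applies only if $\e\ll\sqrt q$. To reach this range we study $m=\inf u/\dist(\cdot,\{u=0\})$. Where this infimum is almost attained, a strong maximum principle makes $\Gamma$ much flatter than elsewhere, and a domain variation then bounds $m$ from below. This bound holds everywhere, and it forces $\e=o(\sqrt q)$.

\subsection{Structure of the paper}
Section \ref{s:tec} lists the results we use. The limit $p\to1$ is studied in Section \ref{s:lim}, and the gap theorem is proved in Section \ref{s:gap}. Sections \ref{s:A}, \ref{s:B} and \ref{s:C} contain the proofs of Theorems A, B and C. The reduction to one phase is carried out in the Appendix.

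\section{Technicalities}\label{s:tec}
We say that open sets $E_k$ converge \emph{geometrically} to $E$ if $\chi_{E_k}\to\chi_E$ in $L^1_{loc}$ and $\partial E_k\to\partial E$ locally in the Hausdorff sense. In that case, if $\partial E_k\ni x_k\to x$ and $r_k\to r>0$, then
\begin{equation}\label{semi}
h_E(x,r)\le\liminf h_{E_k}(x_k,r_k)\le\limsup h_{E_k}(x_k,r_k)\le2h_E(x,2r).
\end{equation}

\subsection{Basic properties of minimizers for fixed $p$}
Let $u$ be a local minimizer.
\begin{itemize}
\item[P.1] $u$ is locally Lipschitz \cite[Theorem C]{DK}. By the usual variations, $u$ is $p$-subharmonic, it is $p$-harmonic off $\Gamma$, and
$$T:=(|\na u|^p+q\chi_{\{u>0\}})I-p|\na u|^{p-2}\na u\otimes\na u$$
is divergence free in the sense of distributions.
\item[P.2] If equi-Lipschitz local minimizers $u_k$ converge locally uniformly to $v$, then $v$ is a local minimizer and $\Omega^+(u_k)\to\Omega^+(v)$ geometrically. This is the standard consequence of non-degeneracy; see \cite[Proposition 3.5 and the proof of Proposition 8.1]{DK}.
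\item[P.3] Let $0\in\Gamma$ and $|\na u|\le L$ in $B_1$. There are positive $h_1,\alpha,\rho,C$, depending on $N,p,L$, such that if $h_u(0,1)\le h_1$, then $\Omega^+\cap B_\rho$ is the supergraph of a function with $C^{1,\alpha}$ norm at most $C$. Moreover $u$ has $C^{1,\alpha}$ norm at most $C$ on each side of this graph, and $|\na u^+|^p-|\na u^-|^p=1$ on it. See \cite[Theorems 4.2 and 5.3]{DK} and \cite{LN,FL}.
\item[P.4] A nonnegative Lipschitz function on $\{x_N\ge0\}$ that vanishes on $\{x_N=0\}$ and is $p$-harmonic where positive equals $ax_N+o(|x|)$ near $0$, for some $a\ge0$ \cite[Appendix]{DPS}.
\item[P.5] If $u\ge0$, then $\Omega^+$ has locally finite perimeter and $\Delta_pu=|D\chi_{\Omega^+}|$ \cite{DP}.
\end{itemize}
By P.2, P.3 and \eqref{semi}, limits of singular points are singular. We also have:
\begin{itemize}
\item[P.6] If $u\ge0$ and $\Phi\in C^1$ touches $u$ from above in $\overline{\Omega^+}$ at $x_0\in\Gamma$, then $|\na\Phi(x_0)|\ge1$.
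\end{itemize}
Indeed, by P.2 and P.4 two successive blow-ups produce a minimizer $a(x\cdot e)^+$ with $0<a\le|\na\Phi(x_0)|$, and $a=1$ by P.3.

Let $\G_p$ be the class of local minimizers in $\R^N$ with $u\ge0$, $|\na u|\le1$ and $\Gamma\ne\emptyset$. It is invariant under rigid motions and under $u\mapsto u(r\,\cdot)/r$. The next statement is a variant of the classification theorems of De Silva and Savin \cite{DS1} and of Bayrami and Fotouhi \cite{BF}. Their settings differ from ours, so we prove it in the Appendix.

\begin{prop}\label{p:one}
Let $1<p<\infty$ and let $u$ be a globally Lipschitz local minimizer in $\R^N$ with $\Gamma\ne\emptyset$. Then $\Omega^+$ is a half-space or $u\in\G_p$. In particular, every blow-up limit of a local minimizer at a singular point belongs to $\G_p$.
\end{prop}

\subsection{Perimeter minimizers}
Let $\M$ be the class of open sets $E\subset\R^N$ that locally minimize perimeter and satisfy $0\in\partial E=\operatorname{spt}|D\chi_E|$. The following facts are classical, see \cite{G}. The class $\M$ is compact in $L^1_{loc}$, and convergence in $\M$ is geometric. Along convergent sequences the perimeter measures converge, and limits of singular points are singular. If $N\le7$, every $E\in\M$ is a half-space. If $N\ge8$, the singular set of $\partial E$ has dimension at most $N-8$. Finally, there are dimensional constants $\bar h,\bar C$ such that for $E\in\M$
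\begin{equation}\label{DG}
h_E(0,1)\le\bar h\quad\Longrightarrow\quad h_E(z,\rho)\le\bar C\rho\quad\text{for }z\in\partial E\cap\overline B_{1/2},\ \rho\le1/4.
\end{equation}

\subsection{A truncation lemma}
We use Stampacchia's method in $W^{1,1}$, where the constants do not involve $p$.

\begin{lemma}\label{l:St}
Let $w$ be Lipschitz in a closed ball, with $w\le0$ on its boundary. Suppose that $\int_{\{w>t\}}|\na w|\le K|\{w>t\}|$ for all $t>0$. Then $\max w\le CK|\{w>0\}|^{1/N}$.
\end{lemma}
\begin{proof}
Let $I(t)=\int(w-t)^+$. By the H\"older and Sobolev inequalities, $I(t)\le CK|\{w>t\}|^{1+1/N}$, and $|\{w>t\}|=-I'(t)$ for a.e.\ $t$. Hence $(I^{1/(N+1)})'\le-cK^{-N/(N+1)}$ on $(0,\max w)$. Integrate, and use $I(0)\le CK|\{w>0\}|^{1+1/N}$.
\end{proof}

\section{Uniform non-degeneracy and the limit $p\to1$}\label{s:lim}
In this section $1<p\le2$ and $u\in\G_p$. We set
$$g=|\na u|,\qquad X=g^{p-2}\na u,\qquad d=\dist(\cdot,\{u=0\}).$$
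We have $\int X\cdot\na\psi=0$ for every compactly supported Lipschitz $\psi$ that vanishes on $\{u=0\}$. Taking for $\psi$ the product of $\min\{u,t\}$ and a cut-off gives
\begin{equation}\label{flux}
\int_{B_r(x)\cap\{u<t\}}g^p\le Ct\,r^{N-1}.
\end{equation}
Since $|X|\le1$, P.5 yields the familiar mean convexity of the zero set, in the form
\begin{equation}\label{out}
\int\psi\,d|D\chi_{\Omega^+}|\le\int_{\Omega^+}|\na\psi|\qquad\text{for compactly supported Lipschitz }\psi\ge0.
\end{equation}

\begin{lemma}\label{l:vol}
There is $c_0=c_0(N)\in(0,1)$ such that $|\{0<u<c_0qr\}\cap B_r(x)|\le Cqr^N$ for all $x\in\R^N$ and $r>0$.
\end{lemma}
\begin{proof}
Let $0<\tau\le1$ and $\beta(t)=\min\{t,(2\tau-t)^+\}$. Let $\eta=\min\{1,(2-|x|)^+\}$ and $v=u-\eta\beta(u)$. Then $0\le v\le u$, and $v=0$ in $B_1\cap\{u\le\tau\}$. By minimality, and since $\int X\cdot\na(v-u)=0$,
$$q|\{0<u<\tau\}\cap B_1|\le\int|\na v|^p-g^p-pX\cdot\na(v-u).$$
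The integrand vanishes a.e.\ outside $\{0<u<2\tau\}\cap B_2$. We have $\na v=a\na u-\beta(u)\na\eta$, where $a=1-\eta\beta'(u)\in[0,2]$. So the integrand is at most $(a^p-1-p(a-1))g^p+8\tau$. The coefficient of $g^p$ is convex in $a$, and it is at most $q$ at $a=0$ and at $a=2$, because $2^q\le1+q$. Thus \eqref{flux} gives
$$|\{0<u<\tau\}\cap B_1|\le C\tau+\frac{8\tau}q|\{0<u<2\tau\}\cap B_2|.$$
Apply this, with $\tau=c_0q$, to all translates and rescalings of $u$. The finite number
$$S=\sup_{x,r}r^{-N}|\{0<u<c_0qr\}\cap B_r(x)|$$
then satisfies $S\le Cq+2^{N+3}c_0S$. Take $c_0=2^{-N-4}$.
\end{proof}

\begin{lemma}\label{l:dens}
If $q$ is smaller than a dimensional constant, then $cq\,d\le u\le d$ in $\R^N$. Moreover, for $x\in\Gamma$ and $r>0$, both $\Omega^+\cap B_r(x)$ and $\{u=0\}\cap B_r(x)$ have measure at least $cr^N$.
\end{lemma}
\begin{proof}
Let $\tau=c_0q$, let $w=\tau(1-|x|)-u$ in $B_1$, and let $A=\{w>t\}$ with $t>0$. Comparison with $u+(w-t)^+$ gives $\int_Ag^p\le(\tau^p+q)|A|$. Since $q^{1/p}\le2q$, H\"older's inequality yields $\int_A|\na w|\le C\tau|A|$. By Lemmas \ref{l:St} and \ref{l:vol},
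$$\tau-u(0)\le C\tau|\{u<\tau\}\cap B_1|^{1/N}\le C\tau\big(q+|\{u=0\}\cap B_1|\big)^{1/N}.$$
For small $q$ it follows that $u(0)\ge\tau/2$ if $d(0)=1$, and that $|\{u=0\}\cap B_1|\ge c$ if $u(0)=0$. Translation and scaling give the lower bound for $u$ and the density of the zero set. The bound $u\le d$ is immediate.

Finally, let $x\in\Gamma$ and $\omega(r)=|\Omega^+\cap B_r(x)|>0$. By \eqref{out}, $\Per(\Omega^+;B_r(x))\le\omega'(r)$ for a.e.\ $r$. The isoperimetric inequality gives $\omega^{1-1/N}\le C\omega'$, so $\omega(r)\ge cr^N$.
\end{proof}

\begin{prop}\label{p:conv}
Let $p_k\to1$, $u_k\in\G_{p_k}$ and $0\in\Gamma(u_k)$. Then a subsequence of $\Omega_k^+=\Omega^+(u_k)$ converges geometrically to some $E\in\M$.
\end{prop}
\begin{proof}
By \eqref{out} the perimeters are locally bounded, so a subsequence converges in $L^1_{loc}$. By Lemma \ref{l:dens} the limit has an open representative $E$ with $\partial E=\operatorname{spt}|D\chi_E|$, and the convergence is geometric. We claim that both $F=E$ and $F=\R^N\setminus E$ satisfy
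\begin{equation}\label{both}
\int|D(\psi\chi_F)|\le\int|\na\psi|\qquad\text{for }\psi\in C_c^\infty(\R^N;[0,1]).
\end{equation}
For $F=\{u_k=0\}$ this is \eqref{out}, and it passes to $F=\R^N\setminus E$ by lower semicontinuity.

For $F=E$, put $K_k=q_k^{-1/(N+1)}$ and $\tau_k=c_0q_kK_k$. By Lemma \ref{l:vol}, $|\{0<u_k<\tau_k\}\cap B_{K_k}|\le C/K_k$. Therefore $\psi_k:=\min\{u_k/\tau_k,\psi\}$ converges to $\psi\chi_E$ in $L^1$. Comparison of $u_k$ with $\max\{u_k,\tau_k\psi\}$ gives
$$\int|\na\psi_k|^{p_k}\le\int|\na\psi|^{p_k}+q_k\tau_k^{-p_k}|\operatorname{spt}\psi|.$$
Since $q_k\tau_k^{-p_k}=\tau_k^{-q_k}/(c_0K_k)\to0$, H\"older's inequality and lower semicontinuity prove \eqref{both}.

By approximation, $\Per(F\cap G)\le\Per(G)$ for every bounded set $G$. Suppose that $F'\supset F$ and $F'\setminus F\Subset B$ for a ball $B$. Take $G=F'\cap B$ and cancel the contributions of $\partial B$. This gives $\Per(F;B)\le\Per(F';B)$. Consequently, whenever $E'\triangle E\Subset B$,
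$$2\Per(E;B)\le\Per(E\cup E';B)+\Per(E\cap E';B)\le\Per(E;B)+\Per(E';B).\qedhere$$
\end{proof}

\section{Flatness at all scales}\label{s:gap}
For $u\in\G_p$ let $\e(u)=\sup\{h_u(x,r):x\in\Gamma,\ r>0\}$.

\begin{prop}\label{p:gap}
There are $\e_*>0$ and $p_*>1$, depending only on $N$, such that if $1<p\le p_*$, $u\in\G_p$ and $\e(u)\le\e_*$, then $\e(u)=0$, that is, $\Omega^+$ is a half-space.
\end{prop}

We argue by contradiction. Throughout this section $u_k\in\G_{p_k}$, $q_k\to0$ and $0<\e_k:=\e(u_k)\to0$. We pass to subsequences without relabelling. Put
$$m_k=\inf_{\Omega_k^+}\frac{u_k}{d_k}\in[cq_k,1],\qquad\lambda_k=\max\{\e_k,\sqrt{q_k}\},\qquad\kappa_k=\frac{q_k}{\lambda_k^2}\in(0,1].$$
These numbers are unchanged by rigid motions and rescalings of $u_k$, which we will choose in several different ways. We may assume that $\kappa_k\to\kappa$, and that $m_k$ and $m_k/\kappa_k$ have limits in $[0,\infty]$.

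\subsection{The limit graph}
For $x\in\Gamma_k$ let $e_k(x,r)$ be a direction for which \eqref{flat} holds with $h=\e_k$. Given $\e_k\le\ell_k\to0$, we call the sequence \emph{$\ell_k$-centred} if $0\in\Gamma_k$ and $|e_k(0,1)-e_N|=O(\ell_k)$.

\begin{lemma}\label{l:graph}
For a subsequence of an $\ell_k$-centred sequence there is a continuous superharmonic function $f$ on $\R^{N-1}$, with $f(0)=0$ and $f=o(|x'|^2)$ at infinity, such that for all $R,\delta>0$ and large $k$
\begin{equation}\label{trap}
\{x_N>\ell_k(f(x')+\delta)\}\subset\Omega_k^+\subset\{x_N>\ell_k(f(x')-\delta)\}\quad\text{in }B_R.
\end{equation}
Moreover, uniformly for $|x'|\le R$ and $|x_N|\le R\lambda_k$,
\begin{equation}\label{dist}
d_k(x)=(x_N-\ell_kf(x'))^++o(\ell_k).
\end{equation}
If $f$ is affine, then $h_{u_k}(0,1)=o(\ell_k)$.
\end{lemma}
\begin{proof}
The directions of two nested balls of comparable radii differ by $O(\e_k)$. By chaining balls, $|e_k(x,r)-e_N|\le C\ell_k\log(8R^2/r)$ for $R\ge1$, $x\in\Gamma_k\cap B_R$ and $r\le4R$, where $C$ is independent of $k$ and $R$. Taking $r=2|x-z|$ we get
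$$|x_N-z_N|\le C\ell_k|x-z|\log\frac{4R^2}{|x-z|}\qquad\text{for }x,z\in\Gamma_k\cap B_R.$$
Also, within $B_R$, $u_k$ is positive above and zero below a horizontal slab of width $O(\ell_k)$. So every vertical line over $B'_{R/2}$ meets $\Gamma_k$ in this slab. By the Arzel\`a--Ascoli argument, the sets $\{(x',x_N/\ell_k):x\in\Gamma_k\cap B_R\}$ converge along a diagonal subsequence to the graph of a continuous $f$ with $f=O(|x'|\log|x'|)$ at infinity. This gives \eqref{trap}, and with it the last assertion. For $x$ as in \eqref{dist} the nearest zero of $u_k$ is at distance $o(1)$, so \eqref{dist} follows from \eqref{trap} and the continuity of $f$.

Suppose that $f$ is not superharmonic. Then there are a ball $B'$ and a smooth $\zeta$ with $\Delta'\zeta>0$ in $\overline{B'}$, such that $\zeta<f$ on $\partial B'$ and $\zeta>f$ somewhere in $B'$. Let $Q=B'\times(-1,1)$ and $\psi=(\ell_k\zeta-x_N)^+$, and let $n(x')$ be the upward unit normal to the graph of $\ell_k\zeta$. For large $k$ we have $\div n<0$. The restriction of $\psi$ to $\overline{\Omega_k^+}\cap Q$ is nontrivial and compactly supported in $Q$. By the divergence theorem and \eqref{out},
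$$\int_{\Omega_k^+\cap Q}\psi\div n-|\na\psi|=\int_{\Omega_k^+\cap Q}\div(\psi n)\ge-\int_Q\psi\,d|D\chi_{\Omega_k^+}|\ge-\int_{\Omega_k^+\cap Q}|\na\psi|,$$
which is a contradiction.
\end{proof}

\subsection{A strong maximum principle}
In the stretched variables $(x',y)=(x',x_N/\lambda_k)$ define
$$U_k(x',y)=u_k(x',\lambda_ky)/\lambda_k,\qquad V_k=U_k/m_k.$$
In these variables the normalized operator $|\na\Phi|^{2-p_k}\Delta_{p_k}\Phi$ becomes
$$\LL_k\Phi=\Delta'\Phi+\frac{(|\na'\Phi|^2+\kappa_k\Phi_y^2)\Phi_{yy}-(1-q_k)\big(2\Phi_y\na'\Phi\cdot\na'\Phi_y+\lambda_k^2D_{x'}^2\Phi[\na'\Phi,\na'\Phi]\big)}{\lambda_k^2|\na'\Phi|^2+\Phi_y^2}.$$
A $p$-harmonic function is $C^1$, and it is smooth where its gradient is nonzero. So if $V_k-\Phi$ has a local minimum at a point where $V_k>0$ and $\Phi_y\ne0$, then $\LL_k\Phi\le0$ there. The opposite inequality holds at a local maximum, and both statements apply to $U_k$ as well. Where $\Phi_y\neq0$, $\LL_k\Phi$ converges to
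$$\LL\Phi=\Delta'\Phi-2\frac{\na'\Phi\cdot\na'\Phi_y}{\Phi_y}+\Big(\frac{|\na'\Phi|^2}{\Phi_y^2}+\kappa\Big)\Phi_{yy}.$$
A direct computation shows that, for smooth $\phi(x',s)$ and $\zeta(x')$,
\begin{equation}\label{shear}
\LL\big[\phi(x',y-\zeta(x'))\big]=\LL\phi-\phi_s\,\Delta'\zeta.
\end{equation}

Let the sequence be $\lambda_k$-centred, with limit graph $f$. Along a subsequence the epigraphs of $V_k$ converge. Thus there is a lower semicontinuous $V:\R^N\to[0,\infty]$ such that $\liminf V_k(z_k)\ge V(z)$ whenever $z_k\to z$, and for each $z$ there are $z_k\to z$ with $V_k(z_k)\to V(z)$. By \eqref{dist}, $V\ge(y-f)^+$. By the usual stability argument, $\LL\Phi\le0$ at every finite local minimum of $V-\Phi$ in $\{y>f\}$ at which $\Phi_y\ne0$.

\begin{lemma}\label{l:smp}
If $V(0,1)=1$, then $V(x',f(x')+1)=1$ for all $x'$, and $f$ is affine.
\end{lemma}
\begin{proof}
In $\{s>0\}$ let $W(x',s)=V(x',f(x')+s)-s\ge0$. The set $F=\{W=0\}$ is relatively closed and contains $(0,1)$. Suppose that a closed ball $\overline B_\rho(z_0)\subset\{s>0\}$ meets $F$ only at a boundary point $z_1$. We claim that $z_1-z_0$ is vertical.

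If it is not, let $b=e^{-A|z-z_0|^2}-e^{-A\rho^2}$. For large $A$ we have $\Delta'b+\kappa b_{ss}>0$ near a small closed ball $O$ centred at $z_1$. For small $\delta>0$ the function $\phi=s+\delta b$ then satisfies $\phi_s>0$ and $\LL\phi=\delta(\Delta'b+\kappa b_{ss})+O(\delta^2)>0$ near $O$. Moreover $W-\delta b$ vanishes at $z_1$ and has a positive lower bound on $\partial O$. Let $\zeta$ be a mollification of $f$, so that $\Delta'\zeta\le0$. If $\zeta$ is close enough to $f$, then $V-\phi(x',y-\zeta(x'))$ has a local minimum at a point with $(x',y-f(x'))$ in the interior of $O$. This contradicts \eqref{shear}, and the claim follows.

By Bony's theorem \cite{B}, a relatively closed set is invariant under the flow of any Lipschitz vector field that is orthogonal to the normals of all its exterior touching balls. So $F$ is invariant under horizontal translations, which is the first assertion.

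If a smooth $\zeta$ touches $f$ from above at $x'$, then $y-\zeta$ touches $V$ from below at $(x',f(x')+1)$. Hence $\Delta'\zeta(x')\ge0$. Thus $f$ is also subharmonic. Being harmonic with subquadratic growth, it is affine.
\end{proof}

\subsection{A lower bound for the slope}
\begin{lemma}\label{l:m}
Either $m_k\to1$ or $m_k/\kappa_k\to\infty$.
\end{lemma}
\begin{proof}
Suppose that $m_k\le1-4\theta$ and $m_k\le K\kappa_k$, for some $\theta\in(0,1/4)$ and $K<\infty$. In this proof the constants may depend on $\theta$ and $K$.

Choose $z_k\in\Omega_k^+$ with $u_k(z_k)\le(1+1/k)m_kd_k(z_k)$. Translate, rescale and rotate so that $d_k(z_k)=|z_k|=\lambda_k$ and the sequence is $\lambda_k$-centred. By \eqref{dist} the stretched points converge to $(0,1)$. So $V(0,1)=1$, and $f$ is linear by Lemma \ref{l:smp}. After a further rotation by an angle $O(\lambda_k)$ we have $f=0$. Applying Lemma \ref{l:smp} to the rotated sequence, we obtain
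$$V\ge y^+,\qquad V(\cdot,1)\equiv1.$$
From now on we drop the index $k$ from $u,p,q,m,\lambda$.

\smallskip
\emph{Step 1.} Let $G_k$ be the set of $x'$ such that $V_k(x',y)<1+2\theta$ for some $y\in(1-\theta,1+\theta)$. We show that
\begin{equation}\label{G}
\liminf_{k\to\infty}|G_k\cap B'_R|\ge cR^{N-1}\qquad\text{for every }R\ge1.
\end{equation}
Fix $z_0=(x_0',1)$. In $B_\theta(z_0)$ let
$$\Phi=y+\tfrac18\theta^2-\tfrac14|z-z_0|^2,\qquad w=\Phi-V_k.$$
Then $\Phi<1+2\theta$ and $\frac12\le\Phi_y\le\frac32$. For large $k$ we have $w<0$ on $\partial B_\theta(z_0)$ and $\max w\ge\theta^2/16$.

Let $A=\{w>t\}$ with $t>0$. Write $\na_\lambda=(\lambda\na',\partial_y)$, $a=\na_\lambda V_k$, $b=\na_\lambda\Phi$ and $\hat b=b/|b|$. Since $u$ is $p$-harmonic in this region, $\int_A|a|^p\le\int_A|b|^p$. It follows that $\int_A|a|\le C|A|$ and, by convexity, that $\int_A|b|^q(|a|-|b|)\le0$. Therefore
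$$\int_A|b|^q(|a|-\hat b\cdot a)\le\int_A|b|^{p-2}b\cdot(b-a)=-\lambda^2\int_A(w-t)|b|^{p-2}\LL_k\Phi\le C\lambda^2|A|.$$
Now $\big|a-|a|\hat b\big|^2=2|a|(|a|-\hat b\cdot a)$, and the horizontal part of $\hat b$ is $O(\lambda)$. So
$$\lambda|\na'V_k|\le C\lambda|a|+\sqrt{2|a|(|a|-\hat b\cdot a)}.$$
By the Cauchy--Schwarz inequality, $\int_A|\na w|\le C|A|$. Lemma \ref{l:St} now gives $|\{w>0\}|\ge c$, and hence $|G_k\cap B'_\theta(x_0')|\ge c$. Summing over disjoint balls proves \eqref{G}.

\smallskip
\emph{Step 2.} We return to the original variables. Fix $R\ge1$; the terms $o(\cdot)$ refer to $k\to\infty$ with $R$ fixed. Let $Q_r=B'_r\times(-1,1)$, $u_N=\partial_Nu$, and
$$\tau=2m\lambda,\qquad S=\{0<u<\tau\}\cap Q_R,\qquad S'=\{0<u<2\tau\}\cap Q_{3R}.$$
We claim that
\begin{equation}\label{key}
\int_S\frac{1-u_N}\lambda+\frac{(u_N)^-}\tau\le CR^{N-3}+o(1).
\end{equation}
Since $f=0$ and $u\ge md_k$, in $Q_{3R}$ we have $u=0$ for $x_N\le-\lambda$ and $u\ge2\tau$ for $x_N\ge5\lambda$.

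Let $\omega(x')$ be a cut-off between $B'_{2R}$ and $B'_{3R}$. Let $\xi(x_N)$ equal $1$ up to $5\lambda$ and decrease to $0$ at $6\lambda$. Test the equation in $Q_{3R}$ with $\min\{u,2\tau\}\,\omega\xi$. Since $|X|\le1$,
$$\int_{S'}\omega g^p\le2\tau\int\omega\,dx'+o(\tau)=\int_{S'}\omega u_N+o(\tau).$$
We also have $g\le q^{-2q}g^p+q^2$, where $q^{-2q}\to1$. Moreover $q^2|S'|=O(q^2\lambda)=o(\tau)$, because $m\ge cq$. Hence
\begin{equation}\label{mono}
\int_{S'}\omega\,(u_N)^-\le\int_{S'}\omega\,(g-u_N)=o(\tau).
\end{equation}

Next we use $\div T=0$. The tensor $T$ vanishes a.e.\ on $\{u=0\}$, and in $\Omega^+$
$$T_{NN}=q(1-g^p)+pg^{p-2}|\na'u|^2,\qquad T_{iN}=-pg^{p-2}u_iu_N\ \ (i<N),\qquad T\na u=q(1-g^p)\na u.$$
Let $\eta(x')$ be a cut-off between $B'_R$ and $B'_{2R}$ with $|\na'\eta|\le2/R$. Let $\beta(t)=\min\{1,(2-t/\tau)^+\}$. Test with the Lipschitz field $\eta^2(5\lambda-x_N)\beta(u)e_N$ in $Q_{2R}$, cut off inside $\{x_N<-\lambda\}$. We get
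$$\int_{S'}\eta^2\beta T_{NN}=\int_{S'}(5\lambda-x_N)\Big(-2p\eta\beta g^{p-2}u_N\na'u\cdot\na'\eta+q\eta^2\beta'(u)(1-g^p)u_N\Big).$$
By Young's inequality, the first term of the last integrand is at most $p\eta^2\beta g^{p-2}|\na'u|^2+C\lambda^2R^{-2}g^p$. Since $\beta'\le0$, the second is at most $6q\lambda\tau^{-1}\eta^2(u_N)^-$. By \eqref{flux} and \eqref{mono},
$$q\int_S(1-g^p)\le C\lambda^2\tau R^{N-3}+o(q\lambda).$$
Divide by $q\lambda$, and note that $\lambda\tau/q=2m/\kappa_k\le2K$. Since $1-u_N\le(1-g^p)+(g-u_N)$ and $\tau\le2\lambda$, this inequality and \eqref{mono} give \eqref{key}.

\smallskip
\emph{Step 3.} Let $x'\in G_k\cap B'_R$, with corresponding height $y$. For large $k$ the segment $I=\{x'\}\times[\theta\lambda/2,y\lambda]$ lies in $\Omega^+$. At its upper end $u<(1+2\theta)m\lambda\le3\tau/4$. If $u\ge\tau$ somewhere on $I$, then $\int_{I\cap S}(u_N)^-\ge\tau/4$. Otherwise $I\subset S$, and
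$$\int_I(1-u_N)\ge\lambda\big(1-\tfrac32\theta-(1+2\theta)(1-4\theta)\big)\ge\tfrac12\theta\lambda.$$
Both terms in the integrand of \eqref{key} are nonnegative. So \eqref{G} and \eqref{key} give $cR^{N-1}\le CR^{N-3}$, which is false for large $R$.
\end{proof}

\begin{lemma}\label{l:small}
Along a subsequence, $\e_k=o(\sqrt{q_k})$ and $m_k\to1$.
\end{lemma}
\begin{proof}
This time we normalize so that the sequence is $\lambda_k$-centred and $h_{u_k}(0,1)\ge\e_k/2$. It suffices to prove that $f$ is affine. Indeed, Lemma \ref{l:graph} then gives $\e_k=o(\lambda_k)$. So $\lambda_k=\sqrt{q_k}$ and $\kappa_k=1$ for large $k$, and $m_k\to1$ by Lemma \ref{l:m}.

If $m_k\to1$, then $V=(y-f)^+$ because $u_k\le d_k$, and Lemma \ref{l:smp} applies. So assume that $m_k/\kappa_k\to\infty$. We only have to show that $f$ is subharmonic. If it is not, there are a ball $B'$, a number $\delta>0$ and a smooth $\zeta$ with $\Delta'\zeta\le-2\delta$ in $\overline{B'}$, such that $\zeta>f$ on $\partial B'$ and $\zeta<f$ somewhere in $B'$. Fix $L>\max_{\overline{B'}}(|f|+|\zeta|)$. In $D=\overline{B'}\times[-L,L]$ consider, for $t\ge0$,
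$$\Phi^t=\phi_k(y-\zeta(x')-t),\qquad\phi_k(s)=\frac{2\kappa_k}\delta\big(1-e^{-\delta s/\kappa_k}\big).$$
For large $k$,
$$\LL_k\Phi^t=\phi_k'\,\LL_k(y-\zeta)+\kappa_k\phi_k''\,(1+\lambda_k^2|\na'\zeta|^2)=\phi_k'\,\big(-\Delta'\zeta-\delta+o(1)\big)>0.$$
On $\partial D\cap\{y<\zeta\}$ we have $\Phi^t<0\le U_k$. On $\partial D\cap\{y\ge\zeta\}$ the function $y-f$ has a positive lower bound. By \eqref{dist} and $m_k/\kappa_k\to\infty$, we get $U_k>2\kappa_k/\delta>\Phi^t$ there. On the other hand, $\Phi^0>0=U_k$ at a fixed point with $\zeta<y<f$.

Decreasing $t$ from a large value, we find $t>0$ such that $\Phi^t$ touches $U_k$ from below at an interior point of $D$. If $U_k>0$ at that point, this contradicts $\LL_k\Phi^t>0$. If $U_k=0$, then $\partial_y\Phi^t=2$ there, which contradicts $|\partial_yU_k|\le1$.
\end{proof}

\subsection{Linearization}
We finish by reducing to a Neumann problem, as in De Silva's method \cite{D}.

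\begin{proof}[Proof of Proposition \ref{p:gap}]
By Lemma \ref{l:small} we may assume that $\kappa_k=1$ and
$$0<\sigma_k:=\max\{\e_k/\lambda_k,\,1-m_k\}\to0.$$
Let $\ell_k=\lambda_k\sigma_k$. We make the sequence $\ell_k$-centred in one of two ways.
\begin{itemize}
\item[(a)] If $\ell_k=\e_k$ along a subsequence, we require $h_{u_k}(0,1)\ge\ell_k/2$.
\item[(b)] Otherwise $\sigma_k=1-m_k$. We then require $d_k(z_k)=|z_k|=\lambda_k$ at a point $z_k$ where $u_k\le(1-\sigma_k/2)d_k$.
\end{itemize}
On $\overline{\{U_k>0\}}$ let $v_k=(U_k-y)/\sigma_k$. By \eqref{dist} and $m_kd_k\le u_k\le d_k$,
\begin{equation}\label{sand}
-f(x')-y-o(1)\le v_k\le-f(x')+o(1)\qquad\text{locally uniformly}.
\end{equation}

Multiply $\LL_k$ by its denominator. Then $w=U_k-y$ is a viscosity solution in $\{U_k>0\}$ of a degenerate elliptic equation $F_k(D^2w,\na w)=0$. The $F_k$ are polynomials with bounded coefficients, linear in the Hessian, and $F_k(M,0)=\operatorname{tr}M$. In particular they are uniformly elliptic near the origin, uniformly in $k$. For such equations Savin's theorem \cite[Theorem 1.1]{S} gives a uniform interior $C^{2,\alpha}$ bound for all solutions with sufficiently small $L^\infty$ norm. Hence $\na U_k\to e_N$ in $C^1_{loc}(\{y>0\})$. By the Schauder estimates, a subsequence of $v_k$ converges in $\{y>0\}$ to a harmonic function $v$. By \eqref{sand} the convergence is locally uniform up to the boundary, and
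$$-f-y\le v\le-f=v(\cdot,0).$$

We claim that $v_y=0$ on $\{y=0\}$ in the viscosity sense. Since $v\le v(\cdot,0)$, no test function with $\phi_y>0$ touches $v$ from below there. Suppose that $\phi$ touches $v$ from above at $z_0=(x_0',0)$ and $\phi_y(z_0)<0$. Adding $\delta y+|x'-x_0'|^2-Ay^2$, with $\delta$ small and $A$ large, we may assume that the contact is strict and that $\Delta\phi<0$ near $z_0$. Then $U_k-y-\sigma_k\phi$ has a local maximum in $\overline{\{U_k>0\}}$ at points tending to $z_0$. These points are not in $\{U_k>0\}$, since $\LL_k(y+\sigma_k\phi)=\sigma_k(\Delta\phi+o(1))<0$. By P.6 they are not on the free boundary either, since $(1+\sigma_k\phi_y)^2+\lambda_k^2\sigma_k^2|\na'\phi|^2<1$. The claim follows.

The even reflection of $v$ is therefore harmonic in $\R^N$, see \cite[Section 2]{D}. It has subquadratic growth, so it is affine and independent of $y$. Thus $v=-f$ and $f$ is affine.

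In case (a) this contradicts Lemma \ref{l:graph}. In case (b), by \eqref{dist}, the stretched height of $z_k$ is $1+o(\sigma_k)$. Hence $v(0,1)\le-1/2$, whereas $v(0,1)=-f(0)=0$.
\end{proof}

\section{The critical flatness constant: Proof of Theorem A}\label{s:A}
Set $h_0=\min\{\bar h,\e_*\}$.

\begin{prop}\label{p:eps}
There is $p_0(N)\in(1,p_*]$ such that if $1<p\le p_0$, $v\in\G_p$, $x\in\Gamma(v)$ and $h_v(x,r)\le h_0$ for some $r>0$, then $x$ is regular.
\end{prop}
\begin{proof}
Fix $\vartheta\le1/8$ with $4\bar C\vartheta<h_0$. If $p$ is close to $1$, then
$$h_v(x,r)\le h_0\quad\Longrightarrow\quad h_v(z,\rho)\le h_0\quad\text{for }z\in\Gamma\cap B_{r/2}(x),\ \vartheta^2r\le\rho\le\vartheta r.$$
Indeed, a sequence of counterexamples with $p_k\to1$, $x=0$ and $r=1$ would contradict Proposition \ref{p:conv}, \eqref{semi} and \eqref{DG}. Iterating with centre $z$, we obtain $h_v(z,\rho)\le h_0$ for all such $z$ and all $\rho\le\vartheta r$.

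Now keep $p$ fixed and let $w\in\G_p$ be a blow-up limit of $v$ at $x$. By P.2 and \eqref{semi}, $\e(w)\le h_0$. So $\Omega^+(w)$ is a half-space by Proposition \ref{p:gap}, and $x$ is regular by P.3.
\end{proof}

\begin{proof}[Proof of Theorem A]
Suppose that $x_0$ is singular and $\liminf_{r\to0}h_u(x_0,r)<h_0$. Then some blow-up limit $v$ satisfies $h_v(0,1)\le h_0$ and is singular at $0$. By Proposition \ref{p:one}, $v\in\G_p$. This contradicts Proposition \ref{p:eps}.
\end{proof}

\begin{corollary}\label{c:usc}
In Proposition \ref{p:conv}, if $x_k\in\NN(u_k)$ and $x_k\to x$, then $x$ is a singular point of $\partial E$.
\end{corollary}
\begin{proof}
Otherwise $2h_E(x,2r)<h_0$ for some $r$. By \eqref{semi} and Proposition \ref{p:eps}, $x_k$ would be regular for large $k$.
\end{proof}

\section{The singular set: Proof of Theorem B}\label{s:B}
\subsection{Dimension $N\le7$}
If (i) fails, blowing up at singular points gives $p_k\to1$ and $v_k\in\G_{p_k}$ with $0\in\NN(v_k)$. By Corollary \ref{c:usc} some $E\in\M$ is singular at $0$. This is impossible for $N\le7$.

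\subsection{Dimension $N=8$}
For $E\in\M$ let $\Theta(E,r)=r^{-7}\Per(E;B_r)$. This quantity is bounded, continuous in $E$ and nondecreasing in $r$. It is constant on $(0,r)$ only if $E$ coincides in $B_r$ with a minimizing cone. A minimizing cone in $\R^8$ is smooth away from $0$. The values of $\Theta$ on these cones form a finite set $\mathcal D$; this consequence of Simon's \L ojasiewicz inequality \cite{Si} is recorded in \cite[Theorem 5.1]{E}, where it is used in a similar way.

There are $\gamma>0$ and $K>1$ such that
\begin{equation}\label{drop}
\Theta(E,K|x|)-\Theta(E,|x|/K)>\gamma\qquad\text{whenever }x\ne0\text{ is a singular point of }\partial E.
\end{equation}
Otherwise compactness would give a minimizing cone with a singular point on $\partial B_1$. Choose $\theta_0<\dots<\theta_n$ outside $\mathcal D$, with gaps at most $\gamma$, such that all values of $\Theta$ lie in $(\theta_0,\theta_n)$. After enlarging $K$ we also have, for every $i$,
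\begin{equation}\label{barrier}
\Theta(E,1)\le\theta_i\quad\Longrightarrow\quad\Theta(E,1/K)\le\theta_i-1/K.
\end{equation}
Otherwise, letting $K\to\infty$, we would find $E$ with $\Theta(E,\cdot)\equiv\theta_i$ on $(0,1)$, so that $\theta_i\in\mathcal D$.

Suppose that (ii) fails. Then there are $p_k\to1$ and local minimizers $u_k$ for which $0$ is a non-isolated singular point. Fix a metric for $L^1_{loc}$ convergence. By Propositions \ref{p:one} and \ref{p:conv} there are $\delta_k\to0$ and integers $j_k$ such that, for every $j\ge j_k$, the dilated set $K^j\Omega^+(u_k)$ is within distance $\delta_k$ of some $E_{k,j}\in\M$. Since $\M$ is compact,
$$\Theta(E_{k,j+l},1)=\Theta(E_{k,j},K^{-l})+o(1)\qquad(l=1,3)$$
as $k\to\infty$, uniformly in $j\ge j_k$. Fix a large $k$. By \eqref{barrier}, the least $i$ with $\Theta(E_{k,j},1)\le\theta_i$ is nonincreasing in $j$, and hence eventually constant. So for all large $j$
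$$\Theta(E_{k,j},1)-\Theta(E_{k,j},K^{-3})\le\gamma+o(1).$$

For infinitely many $j$ the set $K^j\NN(u_k)$ meets the annulus $A=\{K^{-2}\le|x|\le K^{-1}\}$. Let $j\to\infty$ along these indices. We obtain $v_k\in\G_{p_k}$ with a singular point in $A$, and $E_k\in\M$ that satisfies the last inequality and is within distance $\delta_k$ of $\Omega^+(v_k)$. Now let $k\to\infty$. By Corollary \ref{c:usc} the limit $E$ has a singular point in $A$, while $\Theta(E,1)-\Theta(E,K^{-3})\le\gamma$. This contradicts \eqref{drop}.

\subsection{Dimension $N\ge9$}
Fix $s>N-8$. We claim that, if $p$ is close to $1$, $v\in\G_p$ and $0\in\Gamma(v)$, then $\NN(v)\cap\overline B_1$ can be covered by finitely many balls centred on $\NN(v)$ whose radii satisfy $\sum r_i^s\le1/2$.

If not, take counterexamples $v_k$ with $p_k\to1$, and let $E$ be given by Proposition \ref{p:conv}. The singular set of $\partial E$ in $\overline B_1$ is compact and $\mathcal H^s$-null. So it is covered by finitely many open balls with $\sum(2r_i)^s\le1/2$. By Corollary \ref{c:usc} these balls cover $\NN(v_k)\cap\overline B_1$ for large $k$. Recentring those that meet $\NN(v_k)$ and doubling their radii gives a contradiction.

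Rescaling and iterating the claim, we get $\mathcal H^s(\NN(v))=0$ for every $v\in\G_p$.

Let $u$ be a local minimizer with $\mathcal H^s(\NN(u))>0$. We conclude as in Federer's argument, see \cite[Chapter 11]{G}. There are $x_0\in\NN(u)$ and $r_j\to0$ such that $r_j^{-s}\mathcal H^s_\infty(\NN(u)\cap B_{r_j}(x_0))$ is bounded away from zero. Let $v\in\G_p$ be a corresponding blow-up limit. Every open neighbourhood of $\NN(v)\cap\overline B_1$ eventually contains the rescaled singular sets in $B_1$. Therefore $\mathcal H^s_\infty(\NN(v))>0$, a contradiction. This completes the proof of Theorem B.\qed

\section{Proof of Theorem C}\label{s:C}
For $N\le7$ all elements of $\M$ are half-spaces. So by Proposition \ref{p:conv} and \eqref{semi}, $\e(v)\le\e_*$ for all $v\in\G_p$ if $p$ is close to $1$. Propositions \ref{p:one} and \ref{p:gap} then show that $\Omega^+(u)$ is a half-space. The odd reflections of $u^+$ and $u^-$ across $\Gamma$ are entire Lipschitz $p$-harmonic functions. They are affine by Liouville's theorem \cite[Theorem 3.3]{DK}. The relation between the slopes follows from P.3.\qed

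\appendix
\section{Reduction to one phase}
\begin{proof}[Proof of Proposition \ref{p:one}]
As in \cite{DS1}, we look at points where the gradient is almost maximal. For a minimizer $v$ let $\mathcal B_v=|\na v|^p-\chi_{\{v>0\}}$. By P.3 this function extends continuously across the regular part of $\Gamma(v)$.

Assume that $\Omega^+(u)$ is not a half-space, and let $M=\sup_{\{u\ne0\}}\mathcal B_u$. If $M\le0$, then $u^-\equiv0$ and $|\na u|\le1$, as required. Suppose that $M>0$.

\smallskip
\emph{Step 1.} Let $v$ be a Lipschitz local minimizer in $\R^N$ with $\Gamma(v)\ne\emptyset$ and $\mathcal B_v\le M$. Suppose that $\mathcal B_v(x_1)=M$, where either $x_1$ is a regular free boundary point or $v(x_1)\neq0$. We show that $\Omega^+(v)$ is a half-space.

Suppose first that $v(x_1)\ne0$, and let $e$ be the direction of $\na v(x_1)\neq0$. Near $x_1$ the derivative $v_e$ solves a linear uniformly elliptic equation and has an interior maximum. So $\na v$ is constant near $x_1$. By connectedness $v$ is affine in the component of $\{v\ne0\}$ containing $x_1$, and this component is therefore a half-space.

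Apply P.4 to $v^\pm$ in the complementary half-space. We find that the blow-up $w$ of $v$ at a point of the separating hyperplane depends on one variable, say $x_N$, and is linear on each half-line. For $w$ we have $T_{NN}=-q\mathcal B_w$. So $\div T=0$ forces $\mathcal B_w\equiv M$, and both slopes are nonzero. We cannot have $w\le0$, since $w$ is $p$-subharmonic. We cannot have $w\ge0$ either, since a minimizer that is positive a.e.\ is $p$-harmonic. So $w$ changes sign, and by P.3 we have found a regular free boundary point at which $\mathcal B_v=M$.

It remains to treat the case in which $x_1$ is regular. Take the normal at $x_1$, pointing into $\Omega^+(v)$, to be $e_N$. Both one-sided gradients are nonzero, so locally $v(x)=t$ is equivalent to $x_N=\varphi(x',t)$. The function $\varphi$ is $C^{1,\alpha}$ on each side of $\{t=0\}$, and it is a critical point of
$$\int(1+|\na'\varphi|^2)^{p/2}\varphi_t^{-q}+q\chi_{\{t>0\}}\varphi_t.$$
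The integrand is locally uniformly convex in $\na\varphi$ for $\varphi_t>0$. Hence the tangential difference quotients of $\varphi$ solve uniformly elliptic equations in divergence form whose coefficients are $C^\alpha$ on each side. By the Schauder estimates for a flat interface, and by the equation itself, $\varphi$ is $C^2$ up to $\{t=0\}$ from each side. So $v$ is $C^2$ up to $\Gamma(v)$ from each side.

With $\nu=\na v/|\na v|$, the equation reads $q\,\partial_\nu\log|\na v|=-\div\nu$. On $\Gamma(v)$ the right-hand side is determined by the mean curvature, so it is the same from both sides. On each side $|\na v|$ is maximal at $x_1$. So the left-hand side at $x_1$ is nonpositive from one side and nonnegative from the other. Hence $v_{NN}(x_1)=0$ from both sides. By Hopf's lemma $v_N$ is constant near $x_1$ on each side. As above, the two adjacent components of $\{v\ne0\}$ are then half-spaces. This completes Step 1.

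\smallskip
\emph{Step 2.} For $z\in\Gamma(u)$ let $\varrho(z)=\sup\{r:h_u(z,r)\le h_1\}$, with $\sup\emptyset=0$, where $h_1$ is given by P.3. This number is finite. Otherwise the estimate in P.3, applied at arbitrarily large scales, would make $\Omega^+(u)$ a half-space.

Choose $x_k\in\{u\ne0\}$ with $\mathcal B_u(x_k)\to M$, and let $z_k\in\Gamma(u)$ be nearest to $x_k$. Put $r_k=\max\{|x_k-z_k|,\varrho(z_k)\}$. Along a subsequence, $u_k=u(z_k+r_k\,\cdot)/r_k$ converges to a minimizer $v$ with $\mathcal B_v\le M$, and $(x_k-z_k)/r_k\to\bar x$.

If $\bar x\ne0$, the functions $u_k$ are $p$-harmonic and of one sign in a fixed ball about $\bar x$. So they converge in $C^1$ there, and we get $\mathcal B_v(\bar x)=M$ and $v(\bar x)\ne0$. If $\bar x=0$, then $r_k=\varrho(z_k)$ for large $k$, and P.3 gives uniform $C^{1,\alpha}$ estimates near $0$. So $0$ is a regular point of $\Gamma(v)$ and $\mathcal B_v(0)=M$.

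In both cases $\Omega^+(v)$ is a half-space by Step 1. Then $h_u(z_k,2r_k)\to0$ by \eqref{semi}, which contradicts $\varrho(z_k)\le r_k$. Hence $M\le0$.

The last assertion of the proposition follows because a blow-up limit at a singular point is singular at the origin.
\end{proof}

\end{document}
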